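\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{tm}{Theorem}[section]
\newtheorem{lemma}[tm]{Lemma}
\newtheorem{cor}[tm]{Corollary}
\newtheorem{definition}[tm]{Definition}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{abstract}
In a reproducing kernel Hilbert space with a localized kernel, the density of a set of sampling is at least the averaged trace of the kernel. We determine when the strict form of this condition is sufficient. For spaces on $\bR^d$, $d\ge2$, with a smooth, rapidly decaying, non-degenerate and repetitive kernel, it is sufficient if and only if $d=2$ and the space is a weighted Fock space after a quasiconformal change of variables. No group invariance, analyticity or complex structure is assumed. Thus the sampling theorem of Lyubarskii, Seip and Wallst\'en characterizes Fock spaces. In dimension $d\ge3$ sufficiency fails even without the assumption of repetitivity.
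\end{abstract}

\title[Sufficient Density Conditions]{Sufficient Density Conditions in Reproducing Kernel Hilbert Spaces: A Rigidity Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Can one tell that a set of samples determines a function just by counting the samples? Landau \cite{La} showed that counting can rule out stable recovery of bandlimited functions. F\"uhr, Gr\"ochenig, Haimi, Klotz and Romero \cite{FGHKR} proved that the same holds in any reproducing kernel Hilbert space with mild conditions on the geometry and the kernel, and identified the critical density as the averaged trace of the kernel. Bownik and van Velthoven \cite{BV1,BV2} showed that this value is optimal.

Theorems in the opposite direction, which assert that \emph{every} separated set above the critical density is a set of sampling, are much rarer. The principal Euclidean cases are the following.
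\begin{enumerate}
\item Bandlimited functions on the line whose spectrum is an interval \cite{Beu}.
\item Certain shift-invariant spaces on the line with a totally positive generator \cite{GRS}.
\item The Bargmann--Fock space of one complex variable \cite{Ly,SW}.
\item Weighted Fock spaces of one complex variable \cite{BO,OS,MMO}.
\end{enumerate}
All of them involve one real or one complex variable, and their proofs count zeros. This leaves open whether the list reflects the available methods or a real restriction. Which conditions on a kernel make density sufficient?

We show that in dimension $d\ge2$ the list is essentially complete. For periodic kernels the result reads as follows.

\begin{tm}\label{intro}
Let $\cH\subseteq L^2(\bR^d)$, $d\ge2$, have a smooth reproducing kernel $k$ with rapid off-diagonal decay. Assume that $\cH$ is invariant under a lattice of translations, up to smooth unimodular factors, and that $x\mapsto\bC\,k(\cdot,x)$ is an immersion of $\bR^d$ into the projective space of $\cH$. The following are equivalent.
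\begin{itemize}
\item[(a)] Every separated set whose lower Beurling density exceeds the mean value of $k(x,x)$ is a set of sampling for $\cH$.
\item[(b)] $d=2$, and there are a quasiconformal diffeomorphism $\zeta:\bR^2\to\bC$ and a smooth zero-free function $w$ such that
\begin{equation}\label{fock}
\cH=\{w\cdot(F\circ\zeta):F\text{ entire}\}\cap L^2(\bR^2).
\end{equation}
\end{itemize}
\end{tm}

We allow $\zeta$ to reverse the orientation, and we call a space of the form \eqref{fock} a \emph{Fock space}. The main result, Theorem~\ref{main}, replaces periodicity by the much weaker property of repetitivity. It also finds the exact sufficient density for subspaces of Fock spaces, which is the area density of the Bergman metric.

The implication (b)$\Rightarrow$(a) is a variant of the theorems in \cite{BO,MMO}, and we prove it by the method of \cite{BO}. The new result is (a)$\Rightarrow$(b), where the Cauchy--Riemann equations have to be deduced from a counting property. The closest earlier work is the recent preprint \cite{Gauss}, which shows that density characterizes Gabor frames only for Gaussian windows. Gabor spaces are homogeneous under the Heisenberg group, whereas our spaces need not have any symmetry. A more distant relative is Pohl's work \cite{Po} on recognizing complex varieties by their intersections with linear subspaces.

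The proof compares the number of zeros of a function with the number of linear conditions needed to force them. For a holomorphic function, prescribing $m$ Taylor coefficients forces at most $m$ zeros. We show that in any other space there are points where some $m$ conditions force more than $m$ zeros nearby. We impose such conditions at a relatively dense set of points, and spend almost all remaining degrees of freedom on ordinary zeros. The result is a zero set above the critical density.

The theorem has limitations. It concerns smooth kernels on Euclidean space, so it says nothing about the geometries of exponential growth discussed in \cite{FGHKR}. We do not classify the spaces on the line, and we do not prove the corresponding converse for interpolation.

Section~2 states the assumptions and the main result. Section~3 develops the tools, Section~4 contains the proof, and Section~5 gives examples.

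\section{The Rigidity Theorem}

\subsection{Assumptions}\label{ass}
Let $d\ge2$, and let $\cH\subseteq L^2(\bR^d)$ be a complex reproducing kernel Hilbert space with a smooth kernel $k$. We write $k_x=k(\cdot,x)$ and $Pf(x)=\int k(x,y)f(y)\,dy$.

\smallskip\noindent(A) {\bf Assumptions on the size of the kernel.}
\begin{itemize}
\item \emph{Diagonal} (Axiom D): $\inf_xk(x,x)>0$.
\item \emph{Off-diagonal decay} (Axiom OD): $|k(x,y)|\le C_M(1+|x-y|)^{-M}$ for every $M$.
\end{itemize}

\smallskip\noindent(B) {\bf Assumptions on the regularity of the kernel.}
Multiplying $\cH$ by a smooth unimodular function does not affect sampling, so we fix this freedom. Put $A(x)=\operatorname{Im}\nabla_xk(x,y)|_{y=x}/k(x,x)$ and call $k$ \emph{normalized} if $x\cdot A(x)=0$. Every kernel can be normalized by the factor $\exp(-i\int_0^1x\cdot A(tx)\,dt)$, which is unique up to a constant. Let $T_ak$ be the normalization of $k(\cdot+a,\cdot+a)$, and let $f^a$ be the product of $f(\cdot+a)$ with the normalizing factor.
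\begin{itemize}
\item \emph{Bounded geometry} (Axiom BG): $\{T_ak:a\in\bR^d\}$ is bounded in $C^\infty(\bR^d\times\bR^d)$, that is, each derivative is uniformly bounded on each compact set.
\item \emph{Non-degeneracy} (Axiom ND): the Bergman metric
\[
\bg_x(v,v)=\frac{\sup\{|\partial_vf(x)|^2:f\in\cH,\ \|f\|\le1,\ f(x)=0\}}{\pi k(x,x)}
\]
satisfies $\bg_x(v,v)\ge c|v|^2$ for some $c>0$ and all $x,v\in\bR^d$.
\end{itemize}

The \emph{hull} $\Omega$ is the closure of $\{T_ak\}$ in $C^\infty$. It is compact and metrizable, and $\bR^d$ acts on it continuously. We call $k$ \emph{repetitive} if every orbit in $\Omega$ is dense. In that case $\{a:T_ak\in\cU\}$ is relatively dense for every non-empty open $\cU\subseteq\Omega$.

\subsection{Sets and densities}
A set $\Lambda$ is \emph{separated} if the distances between its points are bounded below. It is a \emph{set of sampling} if $\sum_{\lambda\in\Lambda}|f(\lambda)|^2\asymp\|f\|^2$ on $\cH$, and a \emph{set of interpolation} if every sequence in $\ell^2(\Lambda)$ is the restriction of some $f\in\cH$. For a measure $\mu$ put
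\[
D^-_\mu(\Lambda)=\liminf_{r\to\infty}\inf_x\frac{\#(\Lambda\cap B_r(x))}{\mu(B_r(x))},
\]
and define $D^+_\mu$ with $\limsup$ and $\sup$. We write $D_0^\pm$ when $d\mu=k(x,x)\,dx$, and we denote the volume measure of $\bg$ by $\nu$. By \cite[Theorem~1.1 and Corollary~4.1]{FGHKR}, for any kernel satisfying (D) and (OD),
\begin{equation}\label{nec}
\Lambda\text{ sampling}\ \Rightarrow\ D_0^-(\Lambda)\ge1,\qquad
\Lambda\text{ interpolating}\ \Rightarrow\ D_0^+(\Lambda)\le1 .
\end{equation}

\begin{definition}
The space $\cH$ has property {\rm(S)} if every separated set with $D_0^-(\Lambda)>1$ is a set of sampling. It is \emph{holomorphic} if $d=2$ and the complex vector space $\{df(x):f\in\cH,\ f(x)=0\}$ has dimension one for every $x$.
\end{definition}

\subsection{Main result}

\begin{tm}\label{main}
Let $\cH$ satisfy the four axioms of Section~\ref{ass}.
\begin{itemize}
\item[(i)] If $k$ is repetitive, then $\cH$ has property {\rm(S)} if and only if $d=2$ and $\cH$ is a Fock space.
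\item[(ii)] If $\cH$ is holomorphic, then every separated set with $D^-_\nu(\Lambda)>1$ is a set of sampling. For every $\eps>0$ there is a separated set with $D_\nu^-(\Lambda)>1-\eps$ that is not.
\end{itemize}
\end{tm}

\begin{cor}\label{cor}
Let $\cH$ satisfy the four axioms and have property {\rm(S)}. Then $d=2$, and every repetitive kernel in $\Omega$ is the kernel of a Fock space.
\end{cor}

For a periodic kernel, $\Omega$ is a single compact orbit. Then (BG) and repetitivity are automatic, and (D) and (ND) say that $x\mapsto\bC k_x$ is a well-defined immersion. Thus Theorem~\ref{intro} is a special case of Theorem~\ref{main}.

\section{Discussion of the Assumptions and Preliminary Lemmas}

\subsection{The reproducing kernel}
By dominated convergence, each $\omega\in\Omega$ is the kernel of the orthogonal projection onto a space $\cH_\omega$ that satisfies the axioms with the same constants. The metric $\bg$ is computed from derivatives of $k$ on the diagonal, so its coefficients have bounded derivatives of all orders. Moreover,
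\begin{equation}\label{der}
|\partial_x^\alpha\omega(x,y)|\le C_{\alpha,M}(1+|y|)^{-M},\qquad|x|\le1,\ y\in\bR^d,\ \omega\in\Omega .
\end{equation}
For $M=0$ this follows from (BG) and the Cauchy--Schwarz inequality. The general case follows by interpolating between high derivatives and (OD).

Let $\cH^\infty=\{f\in L^\infty:Pf=f\}$. By \eqref{der}, $\|f^a\|_{C^n(B_1(0))}\le C_n\|f\|_\infty$ for $f\in\cH^\infty$ and all $a$.

\begin{lemma}\label{bounded}
If a non-zero $f\in\cH^\infty$ vanishes on a separated set $\Lambda$, then $\Lambda$ is not a set of sampling.
\end{lemma}
\begin{proof}
Let $\chi(x)=(1+\eps|x|)^{-d}$ with $\eps<1$. Then $|\chi(x)-\chi(y)|\le C\eps(1+|x-y|)^d\chi(y)$, so
\[
|P(\chi f)(x)-\chi(x)f(x)|\le C\eps\int(1+|x-y|)^{-d-1}|\chi(y)f(y)|\,dy .
\]
By Schur's test, $\|P(\chi f)\|\ge(1-C\eps)\|\chi f\|$, while the samples of $P(\chi f)$ on $\Lambda$ have $\ell^2$-norm at most $C\eps\|\chi f\|$.
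\end{proof}

Given $L$, we tile $\bR^d$ by cubes $Q$ of side $L$, and let $Q^-$ be the concentric cube of side $L-2\sqrt L$. The next lemma completes a sparse family of functionals by point evaluations, almost up to the critical density. Its proof is blockwise restricted invertibility, in the spirit of \cite{CP}.

\begin{lemma}\label{complete}
Let $m\in\mathbb N$ and constants $C_M'$ be given. There is $R>0$ with the following property. Let $\Gamma$ be a set with mutual distances at least $R$. For $\gamma\in\Gamma$ let $u_{\gamma,1},\dots,u_{\gamma,m}\in\cH$ be orthonormal, with span containing $k_\gamma$, and let $|u_{\gamma,i}(y)|\le C'_M(1+|y-\gamma|)^{-M}$ for all $M$. Then for every $\eps>0$ and all large $L$ there is a separated set $\Lambda_0$, at positive distance from $\Gamma_L=\Gamma\cap\bigcup Q^-$, such that
\begin{equation}\label{count}
\#(\Lambda_0\cap Q)\ge\int_Qk(x,x)\,dx-m\,\#(\Gamma\cap Q^-)-\eps L^d\quad\text{for all }Q.
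\end{equation}
Furthermore, arbitrary bounded data for $\langle f,u_{\gamma,i}\rangle$ $(\gamma\in\Gamma_L)$ and $f(\lambda)$ $(\lambda\in\Lambda_0)$ are attained by some $f\in\cH^\infty$ that depends linearly and boundedly on the data.
\end{lemma}

\begin{proof}
We use the theorem of Spielman and Srivastava \cite{SS}: if $v_1,\dots,v_n$ are vectors, $S=\sum v_i\otimes v_i$ and $0<\theta<1$, then at least $\lfloor(1-\theta)^2\tr S/\|S\|\rfloor$ of them form a Riesz sequence with lower bound $\theta^2\tr S/n$.

For large $R$ the $u_{\gamma,i}$ form a Riesz sequence with bounds $1/2$ and $2$. Fix $Q$. Let $\Pi$ be the projection onto the orthogonal complement of those $u_{\gamma,i}$ with $\gamma\in Q^-$, and put $S_Q=\int_{Q^-}\Pi k_x\otimes\Pi k_x\,dx$. Then $\|S_Q\|\le1$ and
\[
\tr S_Q\ge\int_{Q^-}k(x,x)\,dx-m\,\#(\Gamma\cap Q^-)\ge cL^d,
\]
provided $R$ and $L$ are large. Approximate $S_Q$ by a fine Riemann sum with equal weights, and apply the theorem with $\theta$ a small multiple of $\eps$. We obtain a finite set $\Lambda_Q\subseteq Q^-$ whose cardinality satisfies \eqref{count}, such that $\{\Pi k_\lambda:\lambda\in\Lambda_Q\}$ has lower Riesz bound $c\eps^2$.

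By (BG), $x\mapsto k_x$ is uniformly Lipschitz up to unimodular factors. Hence $\Lambda_0=\bigcup\Lambda_Q$ is separated and stays away from $\Gamma_L$, with constants independent of $L$. In particular the $k_\lambda$ form a Bessel sequence. It follows that the $u_{\gamma,i}$ and $k_\lambda$ belonging to one cube together form a Riesz sequence with bounds independent of $L$.

Consider the Gram matrix of the vectors from all cubes. Its diagonal blocks have size $O(L^d)$, so their inverses have norm $O(L^{d/2})$ on $\ell^\infty$. The remaining entries involve points at distance at least $2\sqrt L$, so they define an operator of norm $O(L^{-M})$ on $\ell^\infty$ for every $M$. For large $L$ the Gram matrix is therefore invertible on $\ell^\infty$, which proves the last assertion.
\end{proof}

\subsection{Jets}
For $\omega\in\Omega$ let $V_n(\omega)$ be the space of homogeneous polynomials $p$ of degree $n$ such that $f=p+O(|x|^{n+1})$ at the origin for some $f\in\cH_\omega$. Put
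\[
W_n(\omega)=V_0(\omega)\oplus\dots\oplus V_n(\omega),\qquad m_n(\omega)=\dim W_n(\omega).
\]
The $n$-jets $j^nf(0)=(\partial^\alpha f(0))_{|\alpha|\le n}$ of the functions in $\cH_\omega$ form the range of the matrix $(\partial_x^\alpha\partial_y^\beta\omega(0,0))_{|\alpha|,|\beta|\le n}$, and $m_n(\omega)$ is its rank. Being lower semicontinuous, bounded and integer-valued, $m_n$ is locally constant on a dense open set. We call $\omega$ \emph{generic} if each $m_n$ is constant near $\omega$. By Baire's theorem, generic kernels are dense in $\Omega$.

On a compact set where $m_0,\dots,m_n$ are constant, the non-zero eigenvalues of the matrices of orders up to $n$ are bounded below. This has three consequences on such a set. The spaces $V_0,\dots,V_n$ depend continuously on $\omega$. Each $p\in V_j(\omega)$, $j\le n$, is the leading term of a function that depends linearly on $p$ and has norm at most $C\|p\|$. Finally, by \eqref{der}, the span of the vectors representing $j^nf(0)$ has an orthonormal basis with uniform rapid decay.

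The following lemma is a classical observation about linear differential equations.

\begin{lemma}\label{jets}
Assume that $m_n(T_x\omega)$ is constant for $x$ in a ball $B$ about $0$.
\begin{itemize}
\item[(i)] All partial derivatives map $V_{n+1}(\omega)$ into $V_n(\omega)$.
\item[(ii)] Let $v$ be a continuous real vector field on $B$ such that, for each $x$, the derivative in the direction $v(x)$ annihilates $V_{n+1}(T_x\omega)$. Then every $f\in\cH_\omega$ with $j^nf(0)=0$ vanishes on each integral curve of $v$ through $0$.
\end{itemize}
\end{lemma}
\begin{proof}
Near any point of $B$ choose $f_1,\dots,f_m\in\cH_\omega$ whose $n$-jets form a basis of the space of $n$-jets, and write $j^nf(x)=\sum c_i(x)j^nf_i(x)$ with smooth $c_i$. For fixed $x$, the function $f-\sum c_i(x)f_i$ has zero $n$-jet at $x$. Let $p\in V_{n+1}(T_x\omega)$ be its term of order $n+1$. Differentiation in a direction $e$ gives
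\[
\sum\partial_ec_i(x)\,j^nf_i(x)=j^n(\partial_ep)(0).
\]
The left side is the $n$-jet of a function in $\cH_\omega$, which proves (i). In case (ii) the $c_i$ are constant along integral curves. Hence the set of points on the curve where $j^nf=0$ is open and closed.
\end{proof}

\subsection{Polynomials with many zeros}

\begin{definition}
A finite-dimensional complex space $W$ of polynomials on $\bR^d$ \emph{has a surplus} if the following exist: disjoint compact subsets $E_1,\dots,E_N$ of a closed ball $B$, with $N>\dim W$, and a Lipschitz map $\Phi$ from a ball about $0$ in $C^1(B)$ to $W$, such that $\Phi(0)\ne0$ and $\Phi(e)+e$ has a zero in each $E_j$ for every $e$ in that ball.
\end{definition}

Call a zero \emph{regular} if the real differential $\bR^d\to\bC$ at that point is onto. If some $p\in W$ has more than $\dim W$ regular zeros, then $W$ has a surplus with $\Phi\equiv p$. We call a linear form \emph{real} if it is a complex multiple of a form with real coefficients.

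\begin{lemma}\label{poly}
Let $V=\bigoplus V_n$ be a graded space of polynomials on $\bR^2$ that is closed under differentiation and contains all linear forms. Then one of the following holds.
\begin{itemize}
\item[(a)] $W_n=V_0\oplus\dots\oplus V_n$ has a surplus for some $n$.
\item[(b)] $V_n=0$ for all large $n$.
\item[(c)] There is a real form $\ell\neq0$ with $\ell^n\in V_n$ for all $n$ and $V_n=\bC\ell^n$ for all large $n$.
\end{itemize}
\end{lemma}

\begin{proof}
If $p$ is a real polynomial of degree $n$ with $n$ simple real roots, then $p(x)+ip(y)$ has $n^2$ regular zeros. This proves (a) when $V$ consists of all polynomials.

Otherwise, the constant coefficient operators annihilating $V$ form a non-zero homogeneous ideal in two variables. In large degrees it agrees with the ideal generated by its greatest common divisor $q$. Let $r=\deg q$. For large $n$, $V_n$ is the kernel of $q(\partial)$ in degree $n$ and has dimension $r$. Thus
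\begin{equation}\label{dimW}
\dim W_n\le rn+C.
\end{equation}
If $r=0$ we have (b). Let $r\ge1$. Suppose that $\partial_v^{\,b}$ divides $q(\partial)$, where $v\in\bC^2$, and let $\ell,\ell'$ be independent linear forms with $\ell(v)=0$. Then
\begin{equation}\label{monomials}
\ell^a\ell'^{\,j}\in V\qquad(a\ge0,\ 0\le j<b).
\end{equation}
This is clear for large $a$ and follows for all $a$ by differentiation.

We shall use an elementary form of Viro's patchworking \cite{Vi}. Let $h_j\in V_j$ for $j_0\le j\le n$, and suppose that $h_j+h_{j+1}$ has at least $N_j$ regular zeros away from the origin. Then for small $t>0$ the polynomial $\sum_jt^{j(j-1)/2}h_j$ has at least $\sum N_j$ regular zeros. Indeed, after the dilation $x\mapsto t^{-j}x$ and division by a constant, it converges to $h_j+h_{j+1}$. In polar coordinates one sees that $h_j+h_{j+1}$ has a regular zero on each ray where $h_j/h_{j+1}$ is negative and its argument has non-zero angular derivative.

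\emph{Case 1: $q$ has two non-proportional linear factors.} Then $V$ contains all powers of two independent forms $\ell_1,\ell_2$. If both are real, the first paragraph gives $n^2$ regular zeros. If not, the M\"obius image of the real projective line under $\ell_1/\ell_2$ is not a line through the origin. Hence the derivative of $\arg(\ell_1/\ell_2)$ is bounded away from zero on some arc of the unit circle where neither form vanishes. Take $h_j=\ell_1^j$ for even $j$ and $h_j=\ell_2^j$ for odd $j$. Then $N_j\ge cj$ for large $j$, and we get $c'n^2$ regular zeros. By \eqref{dimW}, (a) holds.

In the remaining cases $q(\partial)=\partial_v^{\,r}$, and \eqref{monomials} holds with $b=r$.

\emph{Case 2: $\ell$ is not real.} After a real linear change of variables, $\ell=z$. If $r\ge3$, take $h_j=z^j$ for even $j$ and $h_j=z^{j-r+1}\bar z^{\,r-1}$ for odd $j$. The $N_j$ are alternately $2r-3$ and $2r-1$. This gives $(2r-2)n-O(1)$ regular zeros, and $2r-2>r$. If $r\le2$, we use that $\bar z\in V$. By a theorem of Geyer \cite[Corollary~2 and its proof]{Ge}, for each $n>1$ there is a polynomial $p$ of degree $n$ such that $p(z)-\bar z$ has $3n-2$ regular zeros. In both cases (a) follows from \eqref{dimW}.

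\emph{Case 3: $\ell$ is real.} If $r=1$ we have (c). Let $r\ge2$ and choose coordinates with $\ell=x$. Put $n'=n-r+1$ and $b(x)=\prod_{a=1}^{n'}(x-a)$, and let $L_1,\dots,L_{n'}$ be the Lagrange polynomials for the nodes $1,\dots,n'$. For complex polynomials $c_a$ of degree less than $r$,
\[
p_c(x,y)=b(x)(1+iy)+\sum_aL_a(x)c_a(y)\in W_n .
\]
Given $e$, we look for $c$ and real numbers $x_{aj}$ near $a$ such that
\begin{equation}\label{ift}
(p_c+e)(x_{aj},j)=0,\qquad1\le a\le n',\quad0\le j\le r .
\end{equation}
For $e=0$ a solution is $c=0$, $x_{aj}=a$. The linearization there is
\[
(c,\xi)\longmapsto\big(b'(a)(1+ij)\xi_{aj}+c_a(j)\big)_{a,j},\qquad\xi_{aj}\in\bR .
\]
Multiply the entry $(a,j)$ by $1-ij$. Its real part can be adjusted freely by $\xi_{aj}$. Its imaginary part is the value at $y=j$ of $\operatorname{Im}c_a(y)-y\operatorname{Re}c_a(y)$, which is an arbitrary real polynomial of degree at most $r$. So the linearization is onto. By the implicit function theorem, \eqref{ift} has a solution that is a $C^1$ function of $e\in C^1(B)$ near $0$. Put $\Phi(e)=p_{c(e)}$. The number of zeros is $(r+1)n'$, and (a) follows from \eqref{dimW}.
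\end{proof}

\subsection{Holomorphic spaces}\label{holo}
In this subsection $\cH$ is holomorphic. By (ND), a form $\ell$ spanning $\{df(x):f(x)=0\}$ satisfies $|\ell(v)|\ge c|\ell||v|$ for real $v$. These forms therefore define a smooth complex structure of bounded dilatation. The measurable Riemann mapping theorem gives a quasiconformal diffeomorphism $\zeta:\bR^2\to\bC$ with $d\zeta$ proportional to $\ell$. We use $\zeta$ as a coordinate and write $dA$ for Lebesgue measure in it.

Quotients of functions in $\cH$ are holomorphic in $\zeta$ wherever the denominator does not vanish. Since holomorphic line bundles on $\bC$ are trivial, there is a smooth zero-free $w$ such that
\[
\cH\subseteq\cF:=\{wF:F\text{ entire}\}\cap L^2(\bR^2).
\]
The space $\cF$ does not depend on the choices, and $\cH$ is a Fock space exactly when $\cH=\cF$.

Put $K=k(x,x)/|w|^2$. Then $\bg=\rho|d\zeta|^2$ with $\rho=\pi^{-1}\partial\bar\partial\log K$, and $d\nu=\rho\,dA\asymp dx$. Let $\Delta$ be the Laplace--Beltrami operator of $\bg$, let $\kappa$ be its curvature, and put $\varphi_0=\log(K/\rho)$. Then
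\begin{equation}\label{curv}
\Delta\log K=4\pi,\qquad\Delta\varphi_0=4\pi+2\kappa,\qquad\|wF\|^2\asymp\int|F|^2e^{-\varphi_0}dA .
\end{equation}
The form $\kappa\,d\nu$ is the differential of a bounded connection form, so $\int_{B_r(x)}\kappa\,d\nu=O(r)$ uniformly in $x$.

There is $r_0\in(0,1/2)$ such that, for all $x$, we have $|k_x|\asymp1$ on $B_{r_0}(x)$ and this disc has a uniformly bi-Lipschitz holomorphic coordinate $z_x$ vanishing at $x$. One may take $z_x=f/k_x$ with $f$ as in (ND). If $f/w$ is holomorphic on the disc, Cauchy's estimates for $f/k_x$ give, for $|y-x|\le r_0/2$,
\begin{equation}\label{cauchy}
|f(x)|\le C\|f\|_{L^2(B_{r_0}(x))},\quad
|f(y)|\le C|f(x)|+C|y-x|\,\|f\|_{L^2(B_{r_0}(x))}.
\end{equation}
In particular $\cF$ has a bounded reproducing kernel $k^\cF$.

\begin{lemma}\label{pot}
Let $h$ be smooth and bounded, with $\inf_x\int_{B_r(x)}h\,d\nu>0$ for some $r$. Then there is a smooth bounded $u$ with $\inf(h+\Delta u)>0$.
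\end{lemma}
\begin{proof}
The metric $\bg$ is uniformly equivalent to the Euclidean one. Its heat kernel therefore satisfies the Nash--Aronson estimates \cite{SC}: for some $\theta>0$ and all $|z|\le\sqrt t$,
\[
|p_t(x,y+z)-p_t(x,y)|\le C(|z|/\sqrt t)^\theta\,t^{-1}e^{-c|x-y|^2/t}.
\]
In $e^{t\Delta}h(x)=\int p_t(x,y)h(y)\,d\nu(y)$ we may thus replace $p_t(x,\cdot)$ by its Lebesgue average over discs of radius $r$, with error $O(t^{-\theta/2})$. By Fubini's theorem, $\inf e^{t\Delta}h>0$ for large $t$. Take $u=\int_0^te^{s\Delta}h\,ds$, so that $h+\Delta u=e^{t\Delta}h$.
\end{proof}

Put $\cD f=\rho^{-1/2}w\,\bar\partial(f/w)$. The next lemma adapts arguments of Berndtsson and Ortega-Cerd\`a \cite{BO} and of Delin \cite{De}.

\begin{lemma}\label{F}
\begin{itemize}
\item[(i)] $\dist(f,\cF)\le C\|\cD f\|$ for smooth $f\in L^2$, and $|k^\cF(x,y)|\le Ce^{-c|x-y|}$.
\item[(ii)] A separated set $\Lambda$ is a set of sampling for $\cF$ if $D_\nu^-(\Lambda)>1$, and a set of interpolation for $\cF$ if $D^+_\nu(\Lambda)<1$.
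\item[(iii)] $\nu(B_r(x))^{-1}\int_{B_r(x)}k^\cF(y,y)\,dy\to1$ as $r\to\infty$, uniformly in $x$.
\end{itemize}
\end{lemma}

\begin{proof}
We use H\"ormander's theorem \cite{Ho} in the following form. If $\varphi$ is subharmonic and $\Delta\varphi\ge c>0$ as a distribution, then $\bar\partial U=G$ has a solution with
\[
\int|U|^2e^{-\varphi}dA\le\frac4c\int|G|^2e^{-\varphi}\rho^{-1}dA,
\]
provided the right side is finite.

(i) By \eqref{curv} and Lemma~\ref{pot} there is a bounded $u$ with $\inf\Delta(\varphi_0+u)>0$. Let $\tau$ be smooth and bounded, with first and second derivatives at most $\delta$. For small $\delta$, H\"ormander's theorem with $\varphi=\varphi_0+u+\tau$ gives
\begin{equation}\label{horm}
\inf_{f_1\in\cF}\int|f-f_1|^2e^{-\tau}dx\le C\int|\cD f|^2e^{-\tau}dx,
\end{equation}
with $C$ independent of $\tau$. The case $\tau=0$ is the first claim.

Let $|x-y|\ge2$. Let $0\le\chi\le1$ be a cutoff supported in $B_1(y)$ and equal to $1$ on $B_{r_0}(y)$, and let $b$ be the component of $\chi k_x^\cF$ orthogonal to $\cF$. Then $\cD b$ is supported in $B_1(y)$ and $\|\cD b\|\le C$. Since $e^\tau b$ is orthogonal to $\cF$ in $L^2(e^{-\tau}dx)$, \eqref{horm} yields
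\[
\int|b|^2e^\tau dx\le C\int\big(|\cD b|^2+\delta^2|b|^2\big)e^\tau dx .
\]
Fix $\delta$ so small that the last term can be absorbed, and choose $\tau$ with $\tau(y)=0$ and $\tau(x)\ge c\delta|x-y|$. By \eqref{cauchy},
\[
|k^\cF(x,y)|^2\le C\int\chi|k^\cF_x|^2=C|b(x)|\le Ce^{-c'|x-y|}.
\]

(ii) Let $0\le\eta_\lambda\le1$ be translates of one smooth cutoff, equal to $1$ near $\lambda$, with disjoint supports in $B_{r_0/2}(\lambda)\cap\{|z_\lambda|\le1/2\}$. For $0\le s\le1/2$ put
\[
\sigma_s=\sum_{\lambda\in\Lambda}\eta_\lambda\log(|z_\lambda|^2+s^2)\le0 .
\]
Then $\Delta\sigma_s=4\pi(\mu_s-h_s)$, where
\[
\mu_s\,d\nu=\sum_\lambda\frac{\eta_\lambda s^2\,dA(z_\lambda)}{\pi(|z_\lambda|^2+s^2)^2}\quad(s>0),\qquad\mu_0\,d\nu=\sum_\lambda\delta_\lambda .
\]
The functions $h_s$ are smooth and bounded, $h_s\to h_0$ uniformly as $s\to0$, and $h_0$ has $\nu$-integral $1$ over the support of each $\eta_\lambda$.

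Suppose that $D_\nu^-(\Lambda)>1$. By Lemma~\ref{pot} there are $\alpha\in(0,1)$ and a bounded $u$ with $4\pi(\alpha h_0-1)+\Delta u\ge2c>0$. For $f=wF\in\cF$ put $Y=|F|^2K^{-1}e^{u-\alpha\sigma_s}$. For small $s>0$,
\[
\Delta Y\ge Y\,\Delta(u-\alpha\sigma_s-\log K)\ge(c-4\pi\mu_s)Y .
\]
Since $Y$ is integrable, testing against expanding cutoffs gives $c\int Y\,d\nu\le4\pi\int Y\mu_s\,d\nu$. With \eqref{cauchy} we obtain
\begin{align*}
\|f\|^2&\le C\sum_\lambda\int_\bC\Big(|f(\lambda)|^2+|z|^2\|f\|^2_{L^2(B_{r_0}(\lambda))}\Big)\frac{s^2\,dA(z)}{(|z|^2+s^2)^{2+\alpha}}\\
&\le Cs^{-2\alpha}\sum_\lambda|f(\lambda)|^2+Cs^{2-2\alpha}\|f\|^2 .
\end{align*}
For small $s$ this is the lower sampling bound. The upper bound follows from \eqref{cauchy}.

Suppose that $D_\nu^+(\Lambda)<1$. Lemma~\ref{pot}, applied to $4\pi(1-h_0)+2\kappa$, gives a bounded $u$ such that $\varphi=\varphi_0+u+\sigma_0$ satisfies $\Delta\varphi\ge c$. Given $a\in\ell^2(\Lambda)$, put $f_0=\sum a_\lambda\eta_\lambda k_\lambda/k(\lambda,\lambda)$. The function $\sigma_0$ is bounded on the support of $\cD f_0$, so we can solve $\bar\partial U=\bar\partial(f_0/w)$ with $\int|U|^2e^{-\varphi}dA<\infty$. The singularities of $\varphi$ force $U=0$ on $\Lambda$. Hence $f_0-wU\in\cF$ interpolates $a$.

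(iii) By (i), the conditions \eqref{nec} apply to $\cF$. For any $t>0$ there are separated sets with both $D_\nu^\pm$ arbitrarily close to $t$: place $\lfloor t\nu(Q)\rfloor$ points of a fine grid in each large square $Q$. Now apply (ii) and \eqref{nec}, with $t$ slightly above and slightly below $1$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof}
In Steps 1--3 we assume that $k$ is repetitive.

\smallskip
\textbf{Step 1.} \emph{If $W=W_n(\omega_0)$ has a surplus for some generic $\omega_0$, then {\rm(S)} fails.}

Let $N,B,E_j,\Phi$ be as in the definition, and put $m=\dim W$. Give $W$ the norm of $C^1(B)$. Choose $\theta\in(0,1)$ such that $\theta\operatorname{Lip}(\Phi)<1$ and the domain of $\Phi$ contains the closed ball of radius $\theta\sup\|\Phi\|$.

Choose a compact neighborhood $\cU$ of $\omega_0$ on which $m_0,\dots,m_n$ are constant. If $\cU$ is small, there are linear maps $\iota_\omega:W\to W_n(\omega)$ with $\|\iota_\omega p-p\|\le\frac\theta2\|p\|$ for $\omega\in\cU$. By repetitivity there is a relatively dense set $\Gamma$, with mutual distances as large as we wish, such that $T_\gamma k\in\cU$ for $\gamma\in\Gamma$. For large $L$ we have $\#(\Gamma\cap Q^-)\ge2\eps L^d$, with $\eps>0$ independent of $L$ and $Q$.

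Let $u_{\gamma,1},\dots,u_{\gamma,m}$ be an orthonormal basis of the span of the vectors representing $f\mapsto j^nf^\gamma(0)$. For $f\in\cH^\infty$, the numbers $\langle f,u_{\gamma,i}\rangle$ determine this jet. Apply Lemma~\ref{complete} with the above $\eps$, and fix $L$ and $\Lambda_0$.

We now introduce a small scale $s$. Let $\mathbf p=(p_\gamma)_{\gamma\in\Gamma_L}$ be a bounded family in $W$. Split $\iota_{T_\gamma k}p_\gamma$ into homogeneous parts, and let $f_{\gamma,j}\in\cH_{T_\gamma k}$ be the bounded linear lift of the part of degree $j$. Lemma~\ref{complete} provides $f\in\cH^\infty$, depending linearly on $\mathbf p$, with
\[
f|_{\Lambda_0}=0,\qquad j^nf^\gamma(0)=\sum_{j=0}^ns^{n-j}\,j^nf_{\gamma,j}(0),\qquad\|f\|_\infty\le C\|\mathbf p\|_\infty .
\]
Here $C$ does not depend on $s\le1$. By Taylor's formula,
\[
\|s^{-n}f^\gamma(s\,\cdot)-\iota_{T_\gamma k}p_\gamma\|_{C^1(B)}\le Cs\|\mathbf p\|_\infty .
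\]
For small $s$ the linear maps $e_\gamma(\mathbf p)=s^{-n}f^\gamma(s\,\cdot)-p_\gamma$ therefore have norm at most $\theta$. Consequently $\mathbf p\mapsto(\Phi(e_\gamma(\mathbf p)))_\gamma$ is a contraction of the closed ball of radius $\sup\|\Phi\|$ in $\ell^\infty(\Gamma_L;W)$.

Let $\mathbf p$ be its fixed point. Then $\mathbf p\ne0$ because $\Phi(0)\ne0$, and $f\ne0$ because $\theta<1$. Moreover,
\[
s^{-n}f^\gamma(s\,\cdot)=\Phi(e_\gamma)+e_\gamma,
\]
so $f$ has a zero in each set $\gamma+sE_j$. Add one zero from each of these sets to $\Lambda_0$. If $s$ was chosen small compared with $\dist(\Lambda_0,\Gamma_L)$, the resulting set $\Lambda$ is separated, and by \eqref{count},
\begin{equation}\label{gain}
\#(\Lambda\cap Q)-\int_Qk(x,x)\,dx\ge(N-m)\,\#(\Gamma\cap Q^-)-\eps L^d\ge\eps L^d .
\end{equation}
Thus $D_0^-(\Lambda)>1$. By Lemma~\ref{bounded}, $\Lambda$ is not a set of sampling.

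\smallskip
\textbf{Step 2.} \emph{If $d\ge3$, then {\rm(S)} fails.}

Let $\omega_0$ be generic. A single complex linear form on $\bR^d$ has a non-trivial kernel, so (ND) gives $\dim V_1(\omega_0)\ge2$. Hence $V_1(\omega_0)$ contains a form that is not real. Its zeros are regular and fill a subspace of dimension $d-2\ge1$. So $W_1(\omega_0)$ has a surplus, and Step~1 applies.

\smallskip
\textbf{Step 3.} \emph{If $d=2$ and {\rm(S)} holds, then $\cH$ is holomorphic.}

Suppose not. Then $\cU_0=\{\omega:\dim V_1(\omega)=2\}$ is open and non-empty. By Lemma~\ref{jets}(i) and Step~1, each generic $\omega\in\cU_0$ falls under (b) or (c) of Lemma~\ref{poly}. We claim that there are $n$, a non-empty open set $\cU$ on which $m_0,\dots,m_{n+1}$ are constant, and a continuous map $v$ from $\cU$ to the unit circle, such that
\[
\partial_{v(\omega)}V_{n+1}(\omega)=0\qquad(\omega\in\cU).
\]

If some generic $\omega_0\in\cU_0$ satisfies (b), then $V_{n+1}=0$ near $\omega_0$ for some $n$, and a constant $v$ will do. Otherwise choose a generic $\omega_0\in\cU_0$, an integer $n$, and a neighborhood in $\cU_0$ on which the ranks are constant and $\dim V_{n+1}=1$. For generic $\omega$ in this neighborhood, (c) shows that $V_{n+1}(\omega)$ is spanned by a power of a real form. By continuity this holds throughout the neighborhood, and the kernel of the form depends continuously on $\omega$. After shrinking the neighborhood we obtain the claim, with $v$ nearly constant.

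Choose a compact set $\cU'\subseteq\cU$ with non-empty interior. There is $s_0>0$ with $T_x\cU'\subseteq\cU$ for $|x|<s_0$. Define $\Gamma$, $\eps$, $u_{\gamma,i}$ and $\Lambda_0$ as in Step~1, using $\cU'$. By Lemma~\ref{jets}(ii), $k_x$ lies in the span of $u_{\gamma,1},\dots,u_{\gamma,m}$ for all $x$ on a nearly straight arc of length $s_0$ starting at $\gamma$.

Pick $\lambda_0\in\Lambda_0$. Let $f\in\cH^\infty$ have $f(\lambda_0)=1$ and all other data zero. Then $f$ vanishes on $\Lambda_0\setminus\{\lambda_0\}$ and on the arcs at all $\gamma\in\Gamma_L$. Choose $N=m+1$ uniformly separated points close to $\gamma$ on each arc. As in \eqref{gain}, we get a separated zero set with $D_0^->1$. By Lemma~\ref{bounded} this contradicts (S).

\smallskip
\textbf{Step 4.} \emph{Proof of {\rm(ii)}.}

The first assertion follows from Lemma~\ref{F}(ii), since $\cH\subseteq\cF$. For the second, let $G=\sum\xi_ne_n$, where $(e_n)$ is an orthonormal basis of $\cH$ and the $\xi_n$ are independent standard complex Gaussians. Almost surely $G$ is smooth, $G/w$ is entire, and $PG=G$. By the Kac--Rice formula (compare \cite{EK}), the zeros of $G$ have intensity
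\[
\frac{\mathbb E\big[\,|\det dG(x)|\ \big|\ G(x)=0\,\big]}{\pi k(x,x)}\,dx=d\nu(x).
\]

Call a zero $x$ \emph{good} if $|dG^x(0)|\ge1/t$ and $\|G^x\|_{C^2(B_1(0))}\le t$. By (BG), the moments of this $C^2$-norm are bounded uniformly in $x$, also after conditioning on $G(x)=0$. The Kac--Rice formula thus bounds the intensity of the other zeros by $C/t$. Fix $\delta>0$ and then $t$ with $C/t<\delta$. At a zero, $dG$ is a multiple of $d\zeta$. So the inverse function theorem shows that good zeros are uniformly separated and persist under small $C^1$ perturbations, with constants depending only on $t$.

The number of good zeros in $Q^-$ is at most $C_tL^2$. For large $L$ its mean is at least $\nu(Q)-2\delta L^2$. By Markov's inequality, the bound
\begin{equation}\label{size}
\int|G(y)|^2(1+\dist(y,Q))^{-3}\,dy\le L^3
\end{equation}
fails with probability $O(1/L)$. Hence for large $L$ each square has a realization $G_Q$ that satisfies \eqref{size} and has at least $\nu(Q)-3\delta L^2$ good zeros in $Q^-$.

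Put $f=P(\sum_Q1_QG_Q)\in\cH^\infty$. By \eqref{der} and \eqref{size},
\[
\|(f-G_Q)^x\|_{C^1(B_1(0))}=O(L^{-M}),\qquad x\in Q^-,
\]
for every $M$. For large $L$, therefore, $f\neq0$ and $f$ has a zero very near each of the good zeros. These zeros form a separated set with $D_\nu^-\ge1-C\delta$. By Lemma~\ref{bounded} it is not a set of sampling.

\smallskip
\textbf{Step 5.} \emph{Proof of {\rm(i)}.}

If $\cH$ is a Fock space, it is holomorphic and $\cH=\cF$. By Lemma~\ref{F}(iii) we have $D_0^-=D_\nu^-$, so (S) follows from part (ii).

Conversely, let $k$ be repetitive and assume (S). By Steps 2 and 3, $\cH$ is holomorphic. Suppose that $\cH\ne\cF$, and let $\delta>0$. Multiply a non-zero function in $\cF\ominus\cH$ by a wide, slowly varying cutoff and normalize. This gives a smooth $g$, supported in some disc $B_r(0)$, with
\[
\|g\|=1,\qquad\|Pg\|<\delta,\qquad\|\cD g\|<\delta .
\]

The number $|\cD g(x)|$ is a constant multiple of $k(x,x)$ times the $\bg$-length of the $(0,1)$-part of $d(g/k_x)$ at $x$. It is therefore unaffected by multiplying $g$ and $\cH$ by the same unimodular function, and it depends continuously on the kernel. The same is true of $\|Pg\|$. By repetitivity, for all $a$ in a relatively dense set there is $g_a$, supported in $B_r(a)$, with the same three properties.

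Let $P'$ be the projection onto $\cF\ominus\cH$, whose kernel is $k^\cF-k$. For small $\delta$, Lemma~\ref{F}(i) and the Cauchy--Schwarz inequality give
\[
\tfrac12\le\langle P'g_a,g_a\rangle\le\int_{B_r(a)}\big(k^\cF(x,x)-k(x,x)\big)\,dx .
\]
Together with Lemma~\ref{F}(iii), this shows that $D_0^-\ge(1+c)D_\nu^-$ for some $c>0$. For small $\eps$, the non-sampling set of part (ii) then has $D_0^->1$, contradicting (S). Hence $\cH=\cF$.
\end{proof}

\subsection{Kernels that are not repetitive}

\begin{proof}[Proof of Corollary \ref{cor}]
The compact system $\Omega$ has a minimal subsystem, and the kernels in it are repetitive. It thus suffices to show that (S) passes from $\cH$ to every $\cH_\omega$. This is clear if $\omega$ is a translate of $k$. Otherwise choose $a_j$ with $|a_{j+1}|\ge4|a_j|+4j$ and $T_{a_j}k\to\omega$, such that the diagonals of $T_{a_j}k$ and $\omega$ differ by at most $1/j$ on $[-j,j]^d$.

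Let $\Lambda$ be separated, with $D_0^-(\Lambda)>1$ relative to $\omega$. Let $\Lambda'$ agree with $\Lambda+a_j$ on the cube $a_j+[-j,j]^d$ for each $j$, and with a fine lattice at distance at least $1$ from these cubes. Averaging over balls of a fixed large radius shows that, for convex $E\subseteq B_r(x)$ and $r\ge1$,
\[
\#(\Lambda\cap E)\ge(1+c)\int_E\omega(y,y)\,dy-Cr^{d-1}.
\]
A ball of radius $r$ meets $O(\log r)$ of the cubes. Hence $D_0^-(\Lambda')>1$ relative to $k$, and $\Lambda'$ is a set of sampling for $\cH$.

Let $P_j$ be the projection with kernel $T_{a_j}k$. For compactly supported $g\in L^2$ we get
\[
c\|P_jg\|^2\le\sum_{\lambda\in\Lambda'-a_j}|P_jg(\lambda)|^2 .
\]
By (OD) we may let $j\to\infty$. It follows that $\Lambda$ is a set of sampling for $\cH_\omega$.
\end{proof}

\section{Examples}

\subsection{Spectral subspaces}
Consider the operator $(-i\nabla-A)^2+V$ on $\bR^d$, with smooth real coefficients such that $dA$ and $V$ are periodic. Let $\cH$ be the spectral subspace of a bounded part of the spectrum that is separated from the rest by gaps. Its kernel is smooth, decays exponentially, and is periodic up to unimodular factors. No rationality condition on the flux is needed. Assume (D) and (ND).

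If $A=0$, then $\cH$ is invariant under complex conjugation, so by (ND) it is not holomorphic. Hence in every dimension $d\ge2$ there are separated sets above the critical density that are not sets of sampling. For general $A$, property (S) holds exactly when $d=2$ and $\cH$ has the form \eqref{fock}. Spaces of this form appear in physics as vortexable bands and as lowest Landau levels in curved space \cite{LVP,ERC}.

\subsection{Time-frequency analysis}
Let $\cH\subseteq L^2(\bR^{2n})$ be the range of the short-time Fourier transform with a non-zero Schwartz window $g$. The hull is a single point. Axiom (ND) holds because non-zero real combinations of position and momentum operators have no eigenvectors. The space is holomorphic exactly when $n=1$ and $g$, $g'$, $tg$ are linearly dependent, which means that $g$ is a generalized Gaussian. For Schwartz windows we thus recover the conclusion of \cite{Gauss}.

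\subsection{Complex analysis}
The Cauchy--Riemann equations alone do not imply (S). Let
\[
k^\cF(z,z')=e^{\pi z\bar z'-\pi|z|^2/2-\pi|z'|^2/2}
\]
be the kernel of the Bargmann--Fock space, and let $\cH$ be the closed span of $\{k^\cF_\gamma:\gamma\in\Gamma\}$ for a lattice $\Gamma$ of density $\tau<1$. By Lemma~\ref{F}(ii) these vectors form a Riesz sequence. The inverse of their Gram matrix decays exponentially, so $\cH$ satisfies the hypotheses of Theorem~\ref{intro}, and its critical density is $\tau$.

The space $\cH$ is holomorphic, and Lemma~\ref{F}(iii) shows that its Bergman area $\nu$ has mean density $1$. By Theorem~\ref{main}(ii), the exact sufficient density for sampling in $\cH$ is $1$, however small $\tau$ is. Counting samples cannot distinguish $\cH$ from the full Fock space that contains it.

\end{document}
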